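# The Batyrev–Manin upper bound over global function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Batyrev–Manin upper bound, with the conjectured exponent, for every smooth projective variety with positive Fujita invariant over a global function field of sufficiently large characteristic. The main tool bounds the number of solutions of a polynomial system in terms of their tangent spaces, and it holds in every characteristic. It also gives, over every global function field, the $\ell$-torsion conjecture for class groups and the upper bound in Malle's conjecture for groups of order prime to the characteristic.

## 1. Introduction

Let $K=\mathbb F_q(B)$, where $B$ is a smooth projective geometrically connected curve of genus $g$ in characteristic $p$. The height of $x\in\mathbb P^N(K)$ is $h(x)=\deg x^*\mathcal O(1)$. For $u\in K$, $h(u)$ is the degree of the polar divisor $(u)_\infty$.

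Let $X\subset\mathbb P^N_K$ be smooth, with hyperplane class $H$. Its Fujita invariant is
$$a=a(X,H)=\min\{t: K_X+tH\text{ is pseudo-effective}\}.$$
For $a>0$, the function field form of the Batyrev–Manin conjecture [BM] asks for a dense open $U\subset X$ with
$$N_U(d):=\#\{x\in U(K):h(x)\le d\}\ll_\varepsilon q^{(a+\varepsilon)d}\qquad\text{for every }\varepsilon>0. \tag{1}$$
For Fano varieties with the anticanonical height, this is the *linear growth conjecture*.

### Previous results

In characteristic zero, Hacon–Jiang [HJ], Sengupta [Se] and Lehmann–Sengupta–Tanimoto [LST] proved that Manin's predictions are geometrically consistent. These theorems do not bound the number of points. For general Fano fibrations, Lehmann–Riedl–Tanimoto [LRT] obtained a bound of the shape (1) with the height fixed and $p\to\infty$.

Over a fixed field, (1) is known in special cases. These include toric varieties, hypersurfaces with many more variables than their degree [HL], and certain del Pezzo surfaces (see [Ta2]). Glas [Gl] treated constant del Pezzo surfaces, and Tanimoto [Ta1] treated non-constant cubic and quartic ones for large $p$. Both require $q^\varepsilon$ to exceed a constant, so they do not reach the conjectured exponent over any one field.

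### New results

**Theorem A.** *Fix $N$, $D$ and a rational number $\alpha>0$. There is $p_0=p_0(N,D,\alpha)$ with the following property. Let $K$ be a global function field of characteristic $p\ge p_0$. Let $X\subset\mathbb P^N_K$ be smooth, geometrically integral and cut out by forms of degree at most $D$, with $K_X+\alpha H$ pseudo-effective. Then there is a dense open $U\subset X$ such that*
$$N_U(d)\ll_{X,\varepsilon}q^{(\alpha+\varepsilon)d}\qquad\text{for every }\varepsilon>0.$$

Neither $p_0$ nor $U$ depends on $\varepsilon$. In particular, the linear growth conjecture holds for all smooth Fano hypersurfaces in $\mathbb P^N$ once $p\ge p_0(N)$. This includes all smooth cubic surfaces.

Some condition on $p$ is necessary. The Fermat quartic surface satisfies the hypothesis for every $\alpha>0$, yet it is geometrically unirational when $p\equiv3\pmod 4$ [Sh].

The next theorem has no restriction on $p$ or $q$.

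**Theorem B.** *Fix $K$, $n$, $D$ and $\varepsilon>0$. Let $d\ge1$, and let $A_1,\dots,A_n$ be divisors on $B$ whose positive parts have degree at most $d$. Put $L=\prod H^0(B,\mathcal O(A_i))\subset K^n$. Let $F$ be a system of polynomials in $K[Y_1,\dots,Y_n]$ of degree at most $D$, with coefficients of height at most $d$. Then for all $k\ge 0$,*
$$\#\{y\in L: F(y)=0,\ \dim_{\mathbb F_q}(L\cap\ker dF_y)\le k\}\ll_{K,n,D,\varepsilon}q^{k+\varepsilon d}.$$

Here $L\cap\ker dF_y$ is the tangent space at $y$ to the $\mathbb F_q$-scheme of solutions. Bézout's theorem gives only $C^dq^k$.

For a finite separable extension $K'/K$, write $|\Delta_{K'}|=q^{\deg\operatorname{disc}(K'/K)}$, and let $\operatorname{Cl}(K')$ be its group of divisor classes of degree zero.

**Corollary C.** *Fix any global function field $K$, an integer $n\ge2$ and $\varepsilon>0$.*

1. *For each prime $\ell$, every separable $K'/K$ of degree $n$ satisfies $\#\operatorname{Cl}(K')[\ell]\ll_{K,n,\ell,\varepsilon}|\Delta_{K'}|^\varepsilon$.*
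2. *The number of separable $K'/K$ of degree $n$ with $|\Delta_{K'}|\le T$ is $O(T^{1+\varepsilon})$.*
3. *Let $G\subset S_n$ be transitive with $p\nmid\#G$. The number of these extensions with Galois group $G$ is $O(T^{1/\operatorname{ind}G+\varepsilon})$, where $\operatorname{ind}G=\min_{\sigma\ne1}(n-\#\{\text{cycles of }\sigma\})$.*

For general $G$, part 3 was known for $q$ large in terms of $G$, by [ETW], and in sharper form by [LL]. Part 1 is the $\ell$-torsion conjecture. Earlier pointwise work on it, mostly over number fields, gives fixed positive exponents [EV, B+] or treats special Galois groups [KW]. The exponent cannot be $0$ [ST].

All our results are upper bounds, and the constants are ineffective. We claim nothing over number fields.

### Method

For Theorem B, a random congruence, in the spirit of Valiant–Vazirani, makes the tangent bundle negative. We then apply Siegel's lemma to polynomials in the Hasse derivatives of a solution. The gain comes from a divergent harmonic sum, as in Demailly's work on jet differentials [De].

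For Theorem A, we add boundedly many coordinates to a point until its tangent space has dimension about $\alpha d$ or less. This step adapts Miyaoka's slope argument for integrability, the algebraicity argument of Bost [Bo] and Bogomolov–McQuillan, and Viehweg's fibre product trick.

## 2. Proof of Theorem B

### 2.1. Reduction to a negative tangent bundle

We may always assume that the number of equations is at most $\binom{n+D}{D}$.

**Proposition 2.1.** *Fix $q,n,D$ and $c,\gamma>0$, and put $s=\lceil\gamma d\rceil$. Let $F$ be a system in $\mathbb F_q[t][Y_1,\dots,Y_n]$ of degree at most $D$ in $Y$ and at most $cd$ in $t$. Let $S$ be the set of solutions $y\in\mathbb F_q[t]^n$ of degree at most $d$ for which $\ker dF_y$ contains no nonzero polynomial vector of degree at most $d+s$. Then $\#S\le q^{o(d)}$, uniformly in $F$.*

*Proof that Proposition 2.1 implies Theorem B.* Choose a separating element $t\in K$. The bundle $t_*\mathcal O(A_i)$ splits on $\mathbb P^1$, so
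$$H^0(\mathcal O(A_i))=\bigoplus_j\{f_{ij}w_{ij}: f_{ij}\in\mathbb F_q[t],\ \deg f_{ij}\le d_{ij}\}.$$
There are at most $[K:\mathbb F_q(t)]$ terms, with $h(w_{ij})\le d$ and $0\le d_{ij}\le d$. Expand the equations in a fixed basis of $K/\mathbb F_q(t)$ and clear denominators. The new coefficients have degree $O(d)$, since coordinates are traces against the dual basis. Adding the variables $t^{d-d_{ij}}f_{ij}$ lets us take all degree bounds equal to $d$. These operations preserve the solutions and their tangent spaces. So assume that $K=\mathbb F_q(t)$, that $L$ consists of the polynomial vectors of degree at most $d$, and that $k\le n(d+1)$ is an integer.

For a solution $y$ being counted, let $V_y$ be the space of polynomial vectors in $\ker dF_y$ of degree at most $d+s$. Then $\dim V_y\le k+ns$. Take an irreducible polynomial $\varpi$ of degree $k'=k+ns+1$. No nonzero $v\in V_y$ is divisible by $\varpi$, since otherwise $V_y$ would contain the $k'+1$ independent vectors $t^iv/\varpi$, $0\le i\le k'$.

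Hence a random linear form $\lambda$ modulo $\varpi$ is injective on $V_y$ with probability at least $1/2$. Fix a $\lambda$, with coefficients of degree less than $k'$, that works for at least half of the $y$. For each of the $q^{k'}$ residues $r$, adjoin a variable $Y_{n+1}$ and the equation $\lambda(Y)=r+\varpi Y_{n+1}$. Proposition 2.1 applies to the lifts of these $y$. The total count is therefore at most $2q^{k+n\gamma d+o(d)}$. Take $\gamma<\varepsilon/n$. ∎

The rest of this section proves Proposition 2.1, with $K=\mathbb F_q(t)$.

### 2.2. A generic solution

Suppose the proposition fails. Then there are $\theta>0$ and, for infinitely many $d$, systems $F_d$ with $\#S_d\ge q^{\theta d}$. Put $I=\{(d,y):y\in S_d\}$. Call a subset of $I$ *small* if its fibre over $d$ has $O(q^{\theta d/2})$ elements. The small sets form a proper ideal, so there is an ultrafilter $\mathcal U$ on $I$ with no small member.

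Let $\mathbb K=K^I/\mathcal U$. Let $P\subset\mathbb K$ be the subfield represented by functions depending only on $d$. The $F_d$ define a system $F$ over $P$, with a tautological solution $y\in\mathbb K^n$.

The Hasse derivatives $\partial^{(j)}$ with respect to $t$ act on $\mathbb K$ and preserve $P$. Put $y_j=\partial^{(j)}y$. At every index in $I$, this is a polynomial vector of degree at most $d$. The *order* of a monomial in the coordinates of the $y_j$ is the sum of the indices $j$ of its factors. We use the same term for other indexed variables. Put
$$m(j)=\operatorname{trdeg}_PP(y_0,\dots,y_{j-1}).$$
Let $\mathcal H_0(w)$ be the dimension of the $P$-span of the monomials in $y_1,y_2,\dots$ of order at most $w$. Finally, put $f(x)=-\log(1-e^{-x})$. This function is decreasing, and $\int_0^\infty f=\pi^2/6$.

**Lemma 2.2.** *There is $\rho>0$ such that $\liminf m(j)/j\ge\rho$ and, for each fixed $C$,*
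$$\limsup_{\tau\to0^+}\ \tau\log\int_0^\infty(1+w)^C\mathcal H_0(w)e^{-\tau w}\,dw\le\rho\,\pi^2/6 .$$

*Proof.* Let $\rho=\inf m(Q)/Q$, where $Q$ runs over the powers of $p$.

Fix $Q$ and write $y=\sum_{i<Q}t^i\eta_i$, where the coordinates of the $\eta_i$ lie in the field $\mathbb K^Q$ of $Q$-th powers. The $\eta_i$ and $y_0,\dots,y_{Q-1}$ are related by an invertible triangular matrix over $K$. The element $t$ is a $p$-basis of both $P$ and $\mathbb K$. Thus $\mathbb K^Q/P^Q$ is separable, and $P$ and $\mathbb K^Q$ are linearly disjoint over $P^Q$.

So the coordinates of the $\eta_i$ contain a separating transcendence basis $v$ of $P^Q(\eta)/P^Q$, of size $m(Q)$. Each coordinate $\zeta$ satisfies an equation $\Phi_\zeta(v,\zeta)=0$ over $P^Q$ whose derivative $\Phi'_\zeta(v,\zeta)$ in the last variable is nonzero.

These relations hold on a member of $\mathcal U$. On that set, $d$ and $v$ determine $y$ up to $O_Q(1)$ choices, and for given $d$ the tuple $v$ takes at most $q^{m(Q)(d/Q+1)}$ values. The set is not small, so $m(Q)/Q>\theta/2$. Hence $\rho>0$.

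The operators $\delta_l=\partial^{(Ql)}$ form a Hasse derivation of $\mathbb K^Q$ preserving $P^Q$. For $Ql\le j<Q(l+1)$, the vector $y_j$ is a $K$-linear combination of the $\delta_l\eta_i$. Let $\kappa$ be the list of all $\zeta$ and all $1/\Phi'_\zeta(v,\zeta)$, and put $c_Q=1+\max\deg\Phi_\zeta$. We claim:

$(*)$ For $l\ge1$, $\delta_l\zeta$ is a $P$-linear combination of products of a monomial in $\kappa$ of degree at most $c_Q(2l-1)$ and a monomial in $\delta_1v,\delta_2v,\dots$ of order at most $l$.

To see this, apply $\delta_l$ to $\Phi_\zeta(v,\zeta)=0$ and solve for $\delta_l\zeta$. In each resulting term, the factors $\delta_{l_i}\zeta$ with $l_i\ge1$ satisfy $l_i<l$ and $\sum l_i\le l$. Hence $\sum(2l_i-1)\le2l-2$, and $(*)$ follows by induction.

By $(*)$, $m(j+Q)-m(j)\le m(Q)$ whenever $Q\mid j$. Choose $Q$ with $m(Q)/Q\le\rho+\epsilon$. For a multiple $j$ of $Q$, let $Q'$ be the power of $p$ with $j\le Q'<pj$. Then
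$$m(j)\ge\rho Q'-(\rho+\epsilon)(Q'-j)\ge(\rho-p\epsilon)j.$$
Since $m$ is nondecreasing, the first assertion follows.

Again by $(*)$, $\mathcal H_0(w)$ is at most $(2+w)^{O_Q(1)}$ times the number of monomials in the $\delta_lv$, $l\ge1$, of order at most $w/Q$. For any $\tau'>0$, that number is at most
$$e^{\tau'w}\prod_{l\ge1}(1-e^{-\tau'Ql})^{-m(Q)}\le\exp\Big(\tau'w+\frac{\pi^2m(Q)}{6Q\tau'}\Big).$$
Take $\tau'=(1-\epsilon)\tau$ and integrate. Then let $\tau\to0$, and finally $\epsilon\to0$. ∎

### 2.3. Using negativity

Fix an index $(d,y)$ and put $J=dF_y$. On $K_\infty=\mathbb F_q((1/t))$ write $|\cdot|=q^{\deg}$, and give $K_\infty^n$ the norm
$$\|v\|=\max(q^{-d-s}|v|,\ |Jv|).$$
By hypothesis, every nonzero polynomial vector has norm at least $1$.

By Mahler's lattice reduction, $\mathbb F_q[t]^n$ has a basis $a_1,\dots,a_n$ with $\|\sum c_ia_i\|=\max|c_i|\|a_i\|$ for all $c_i\in K_\infty$. Each $a_i$ occurs in the expansion of some standard basis vector, so $\|a_i\|\le q^{O(d)}$. Thus the matrix $\mathbf a=(a_1,\dots,a_n)$ and its inverse $\omega$ have polynomial entries of degree $O(d)$. Moreover $|\omega v|\le\|v\|$ for all $v$.

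The map $v\mapsto(t^{-d-s}v,Jv)$ is an isometric embedding into a space with the maximum norm. Extending the rows of $\omega$ to that space without increasing their norms gives
$$\omega=E+\Gamma J,\qquad |E|\le q^{-d-s},\quad|\Gamma|\le1.$$
Truncate $\Gamma$ and absorb the error in $E$. We may then assume that $t^M\Gamma$ and $t^ME$ are polynomial, where $M=O(d)$ depends only on $d$.

For $j\ge1$ put
$$z_j=\omega y_j,\qquad e_j=Ey_j,\qquad l_j=\Gamma Jy_j,\qquad\text{so that }z_j=e_j+l_j.$$
Let $u=(u_1,\dots,u_\nu)$ list the entries of $y$, $\mathbf a$, $\omega$ and $t^M\Gamma$. There is $C_0$, independent of $j$ and of the index, such that $M\le C_0d$ and:

- $u$ and $z_j$ are polynomial, of degree at most $C_0d$;
- $t^Me_j$ and $t^Ml_j$ are polynomial, with $\deg e_j\le-\gamma d$ and $\deg l_j\le C_0d$.

All these quantities define elements of $\mathbb K$. Applying $\partial^{(j)}$ to $F(y)=0$ expresses $Jy_j$ as a polynomial over $P$ in $y_0,\dots,y_{j-1}$, of degree at most $D$ and order at most $j$. Substituting $y_i=\mathbf az_i$ for $i\ge1$ gives:

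$(**)$ $l_j$ is a polynomial over $P$ in $u,z_1,\dots,z_{j-1}$, of degree at most $D+1$ in $u$ and of order at most $j$.

### 2.4. A recursion for Hilbert functions

Let $A>0$ be a parameter, and put $\psi(j)=\max(j/2,\ j-A)$. This function is superadditive, and $\psi(j)-\psi(j-1)\ge1/2$. Give each coordinate of $z_j$ the weight $\psi(j)-1/4$. Give each $u_i$ the weight $\vartheta=1/(8D+8)$.

Let $R(w)\subset\mathbb K$ be the $P$-span of the monomials in $u,z_1,z_2,\dots$ of weight at most $w$. Put $\mathcal H(w)=\dim_PR(w)$.

In a monomial occurring in $(**)$, the $z$-factors have total weight at most $\psi(j)-1/2$. This is checked separately for no factor, one factor, and at least two factors. Therefore, coordinatewise,
$$l_j\in R(\psi(j)-3/8),\qquad e_j\in R(\psi(j)-1/4). \tag{2}$$

**Lemma 2.3.** *There are $c_1,C_1>0$, independent of $A$, $w$ and the integer $b\ge1$, with the following property. The monomials of weight at most $w$ whose $z$-degree lies in $[b,2b)$ span a space of dimension at most $C_1\mathcal H(w-c_1b)$.*

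*Proof.* Fix $\epsilon>0$ with $(\nu+1)\epsilon C_0-(1-\epsilon)\gamma\le-\gamma/2$. The monomials in which some $u_i$ has exponent greater than $\epsilon b$ span a space of dimension at most $\nu\mathcal H(w-\vartheta\epsilon b)$.

Let $G$ be one of the other monomials. Substitute $z_j=e_j+l_j$ and expand. Write $G=G'+G''$, where $G'$ collects the terms with at most $\epsilon b$ factors taken from the $l_j$. At every index,
$$\deg G'\le-\gamma bd/2,$$
and $t^{2bM}G''$ is a polynomial of degree at most $C_2bd$, for a constant $C_2$. By (2), $G''\in R(w-\epsilon b/8)$.

Let $G_1,\dots,G_k$ be $P$-linearly independent monomials of this kind, and put $r=\mathcal H(w-\epsilon b/8)$. The $G_i''$ span a $P$-space of dimension at most $r$. Elements of $P$ depend only on $d$. So there is $I'\in\mathcal U$ such that, for each $d$, the vectors
$$(G''_1,\dots,G''_k)(d,y),\qquad(d,y)\in I',$$
span a $K$-space of dimension at most $r$.

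For each $d$ we seek polynomials $\lambda_1,\dots,\lambda_k\in\mathbb F_q[t]$ of degree less than $\gamma bd/2$ such that $\sum\lambda_iG_i''=0$ at all these indices. It suffices to impose this at $r$ or fewer of them. That gives at most $r(C_2+\gamma+1)bd$ linear equations over $\mathbb F_q$, in at least $k\gamma bd/2$ unknowns.

If $k>2r(C_2+\gamma+1)/\gamma$, there is a nonzero solution for every $d$. On $I'$, the sum $\sum\lambda_iG_i=\sum\lambda_iG_i'$ is then a polynomial of negative degree, hence zero. The $\lambda_i$ define elements of $P$, not all zero, contradicting independence. So $k\le2r(C_2+\gamma+1)/\gamma$, which proves the lemma. ∎

### 2.5. The contradiction

Fix $L_0$ with $C_1\sum_{i\ge0}\exp(-c_12^iL_0)\le1/2$. Fix $\sigma\in(0,1)$. For small $\tau>0$, put
$$A=\sigma/\tau,\qquad b_0=\lceil L_0/\tau\rceil,\qquad\Lambda=\int_0^\infty\mathcal H(w)e^{-\tau w}\,dw.$$
The integral is finite because the weights are positive and grow linearly in $j$.

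*Upper bound.* Let $\mathcal H_{\rm low}(w)$ be the dimension spanned by the monomials of weight at most $w$ and $z$-degree less than $b_0$. By Lemma 2.3,
$$\mathcal H(w)\le\mathcal H_{\rm low}(w)+C_1\sum_{i\ge0}\mathcal H(w-c_12^ib_0).$$
Integrating gives $\Lambda\le2\int_0^\infty\mathcal H_{\rm low}(w)e^{-\tau w}dw$.

A monomial counted by $\mathcal H_{\rm low}(w)$ has order at most $w+(A+1)b_0$ and total degree at most $w/\vartheta$. Substituting $z_j=\omega y_j$ gives
$$\mathcal H_{\rm low}(w)\le(1+w/\vartheta)^\nu\,\mathcal H_0(w+(A+1)b_0).$$
So, by Lemma 2.2, as $\tau\to0$,
$$\tau\log\Lambda\le\rho\pi^2/6+\sigma L_0+o(1). \tag{3}$$

*Lower bound.* For each $j\ge1$ choose $m(j+1)-m(j)$ coordinates of $y_j$, so that all the chosen coordinates are algebraically independent over $P$. The coordinates of $y_j=\mathbf az_j$ lie in $R(\psi(j))$. Counting monomials in the chosen coordinates gives
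$$\log(\tau\Lambda)\ge\sum_{j\ge1}(m(j+1)-m(j))f(\tau\psi(j)).$$
By partial summation and Lemma 2.2,
$$\tau\log\Lambda\ge\rho\int_0^\infty f(\max(x/2,x-\sigma))\,dx-o(1)=\rho\Big(\frac{\pi^2}6+\int_0^\sigma f\Big)-o(1). \tag{4}$$

Since $f(x)\ge\log(1/x)$, (3) and (4) give $\rho\log(1/\sigma)\le L_0$. This is false for small $\sigma$. Proposition 2.1 and Theorem B follow. ∎

### 2.6. A variant for rational functions

For a closed subscheme $Y\subset\mathbb A^n_K$ and a point $y=(y_1,\dots,y_n)\in Y(K)$, put
$$\mathfrak g_Y(y)=\{v\in T_yY: v_i\in H^0(\mathcal O(2(y_i)_\infty))\text{ for all }i\}.$$

**Corollary 2.4.** *Suppose $Y$ is defined by polynomials of degree at most $D$, with coefficients of height at most $d$. The number of $y\in Y(K)$ with all $h(y_i)\le d$ and $\dim\mathfrak g_Y(y)\le k$ is $O_{K,n,D,\varepsilon}(q^{k+\varepsilon d})$.*

*Proof.* Fix an effective representative of each of the $O(d)$ effective divisor classes of degree at most $d$. Write $y_i=s_i/s_i'$, where $s_i,s'_i$ are sections without common zero of $\mathcal O(A_i)$, for one of these representatives $A_i$. Multihomogenize the equations.

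The formula $(v_i,v_i')\mapsto(s_i'v_i-s_iv_i')/s_i'^2$ maps the tangent space of the new system to $\mathfrak g_Y(y)$. Its kernel has dimension at most $n$. Apply Theorem B and sum over the $O(d^n)$ choices of $(A_i)$. ∎

## 3. Proof of Corollary C

Curves in this section are smooth, projective and connected over $\mathbb F_q$. Fix $m$ and a finite group $G$. Let $C_0\to\mathbb P^1$ be finite and separable. Consider finite separable maps $\phi:C\to C_0$, with an action of $G$ over $C_0$, such that $C\to\mathbb P^1$ has degree $m$ and discriminant of degree at most $d$. Put $N_\phi=\phi^*T_{C_0}/T_C$.

**Claim.** *Uniformly in $C_0$, there are $O(q^{k+\varepsilon d})$ isomorphism classes of such covers with $\dim H^0(N_\phi)^G\le k$.*

*Proof.* Let $\mathcal E$ and $\mathcal E_0$ be the direct images of $\mathcal O_C$ and $\mathcal O_{C_0}$ on $\mathbb P^1$. Both are sums of line bundles $\mathcal O(-e_i)$ with $0\le e_i\le d$. Fix one of the $O(d^m)$ splitting types of $\mathcal E$.

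A cover is described by a multiplication on $\mathcal E$, an algebra map $\mathcal E_0\to\mathcal E$ and an action of $G$. The axioms form a system as in Theorem B, with boundedly many variables, degree at most $3$ and heights $O(d)$.

Put $e=h^0(\mathcal End\,\mathcal E)$. The group $\operatorname{Aut}\mathcal E$ has $\gg_m q^e$ elements, and a cover has at most $m$ automorphisms. So each isomorphism class gives $\gg q^e$ solutions.

A tangent vector at such a solution defines a first-order deformation of $\phi$ with $C_0$ fixed, hence a class in $H^0(N_\phi)^G$. If that class vanishes, the deformation of $\phi$ is trivial. So is the deformation of the action, because a separable cover has no infinitesimal automorphisms. The tangent vector then comes from $H^0(\mathcal End\,\mathcal E)$. Thus the tangent space has dimension at most $e+k$. Apply Theorem B and divide by $q^e$. ∎

Now fix a separable map $B\to\mathbb P^1$.

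For part 1, let $C_0$ be the curve of $K'$, let $G=1$, and count étale covers of degree $\ell$. Here $N_\phi=0$. By class field theory there are at least $(\#\operatorname{Cl}(K')[\ell]-1)/(\ell-1)$ such covers.

For part 2, take $C_0=B$ and $G=1$. Then $h^0(N_\phi)=\deg\operatorname{disc}(K'/K)$.

For part 3, let $C\to B$ be the Galois closure, which is tame. At a geometric branch point it has the local form $t=s^e$. The inertia invariants of $\overline{\mathbb F}_q[s]/(s^{e-1})\cdot\partial_t$ have dimension one. So $\dim H^0(N_\phi)^G$ is the degree of the reduced branch divisor, which is at most $\log_qT/\operatorname{ind}G$. The discriminant of $C\to\mathbb P^1$ has degree $O(1+\log T)$, so the Claim applies. ∎

## 4. Two facts in characteristic zero

**Lemma 4.1.** *Let $X$ be a smooth projective variety over an algebraically closed field of characteristic zero. Let $H$ be ample and $\alpha\in\mathbb Q_{>0}$, and suppose $K_X+\alpha H$ is pseudo-effective. There is a proper closed $V\subset X$ such that, for every positive-dimensional subvariety $Z\not\subset V$, the divisor $K_{\widetilde Z}+\alpha H$ is pseudo-effective on a resolution $\widetilde Z$.*

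*Proof.* By [HJ, Theorem 1.1], on a smooth uniruled variety with an ample $\mathbb Q$-divisor, all subvarieties with larger Fujita invariant lie in one proper closed subset. Apply this to $X\times\mathbb P^1$ with the divisor $H+(2/\alpha)[\mathrm{pt}]$, whose invariant is $\alpha$, and to the subvarieties $Z\times\mathbb P^1$. ∎

Let $Z\subset\mathbb P^N$ be a geometrically integral variety of positive dimension in characteristic zero, and let $E$ be its smallest field of definition. A *log smooth model* of $Z$ consists of:

- a morphism $\pi:W\to T$ of smooth projective $\mathbb Q$-varieties with function fields $E(Z)\supset E$, such that $W\to\mathbb P^N$ is a morphism;
- simple normal crossing divisors $\Delta_T$ and $\Delta_W=\pi^{-1}(\Delta_T)_{\rm red}$, such that $\pi^*\Omega_T(\log\Delta_T)$ is a subbundle of $\Omega_W(\log\Delta_W)$.

By toroidalization [ADK, Theorem 1.1], such models exist and dominate any given projective model. (Horizontal boundary components can be discarded without losing the subbundle condition.) Put
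$$K^{\log}_{W/T}=K_W+\Delta_W-\pi^*(K_T+\Delta_T).$$
Call a divisor *$\mathbb Q$-effective* if some positive multiple has a nonzero section.

**Lemma 4.2.** *Suppose $K_{\widetilde Z}+\alpha H$ is pseudo-effective, with $\alpha\in\mathbb Q_{>0}$. For every ample $A$ on $T$ there is a rational $\eta>0$ such that $K^{\log}_{W/T}+\alpha H-\eta\pi^*A$ is $\mathbb Q$-effective.*

*Proof.* The varieties $W$ and $T$ are geometrically integral over the algebraic closure of $\mathbb Q$ in $E$. Extend scalars from that number field to $\mathbb C$. We omit pullbacks from the notation.

*Step 1: the weakly semistable case.* By [AK, Theorem 0.3 and §6], there are an alteration $T_1\to T$, with $T_1$ smooth, and a weakly semistable modification $W_1\to T_1$ of the pulled-back family. This morphism is toroidal and flat, with reduced fibres and no horizontal boundary, and $W_1$ is Gorenstein. Its relative log canonical divisor is $K_{W_1/T_1}$.

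Let $W_1^s$ be the $s$-fold fibre product over $T_1$. It is flat over $T_1$, Gorenstein, integral and smooth in codimension one, hence normal. Let $Y\to W_1^s$ be a resolution that is an isomorphism on the generic fibre. Put $H_s=\sum\mathrm{pr}_i^*H$.

For large $s$, the coordinates of $s$ independent generic points of $Z$ determine its equations, and so generate a field containing $E$. Thus $Y\to(\mathbb P^N)^s$ is generically finite onto its image, and $H_s$ is nef and big. Given an ample $A_1$ on $T_1$, we can therefore write $\alpha H_s\sim_{\mathbb Q}\Gamma+2\eta_1A_1$, with $(Y,\Gamma)$ klt and $\eta_1>0$.

By nonvanishing [BCHM, Theorem D], for a sufficiently divisible $m\ge1/\eta_1$ there is a nonzero section $\sigma$ of $m(K+\alpha H)$ on the generic fibre of $W_1$. By [Fu, Theorem 1.1], the direct image $\mathcal E$ of $\mathcal O(m(K_{Y/T_1}+\Gamma))$ is weakly positive. So $(\operatorname{Sym}^b\mathcal E)^{**}\otimes\mathcal O(bA_1)$ is generically generated by global sections for some $b>0$.

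Put $\eta_2=2\eta_1-1/m>0$. Since $W_1^s$ is normal and flat over $T_1$, these sections give global sections of
$$bm(K_{W_1^s/T_1}+\alpha H_s-\eta_2A_1).$$
On the generic fibre their span contains $(\sigma^{\boxtimes s})^b$, which is nonzero on the diagonal. So one of them is nonzero on the diagonal. Hence $K_{W_1/T_1}+\alpha H-(\eta_2/s)A_1$ is $\mathbb Q$-effective. Choose $A_1$ with $A_1-A$ ample. Then the same holds with $A$ in place of $A_1$.

*Step 2: descent.* Choose a smooth modification $T_2\to T_1$ with a simple normal crossing divisor $\Delta_2$ containing the preimages of the boundaries of $T$ and $T_1$. Form the saturated logarithmic base changes $W'$ of $W$ and $W_1'$ of $W_1$ to $(T_2,\Delta_2)$. Log smoothness and relative log differentials are preserved by base change [Ka]. So both varieties are toroidal, with boundary the full preimage of $\Delta_2$, and their relative log canonical divisors are the pullbacks of the original ones.

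The two varieties are birational over $T_2\times\mathbb P^N$. On a common log resolution, the log canonical divisor exceeds the pullback of either log canonical divisor by an effective exceptional divisor. Hence $\mathbb Q$-effectivity of $K^{\log}+\alpha H-\eta A$ passes from $W'_1$ to $W'$. Finally, push forward along the alteration $W'\to W$. ∎

## 5. Proof of Theorem A

### 5.1. Good points

Fix equations for $X$. For each $\ell>2g$, order the closed points of $B$ of degree $\ell$. For each such point $\mathfrak p$, choose $f_{\mathfrak p}\in K$ with polar divisor $\mathfrak p$.

Start from $1$, the coefficients of $X$, and the $f_{\mathfrak p}$ for the first $c$ points of each degree $\ell\in(2g,d]$. Let $\Pi(c,d)$ be the set of elements of height at most $cd$ obtained from these by at most $c$ field operations. Its size is bounded by a polynomial in $d$ for fixed $c$.

Call a point $x\in X(K)$ of height $d$ *$c$-good* if there are $n\le c$, a closed subscheme $Y\subset\mathbb A^n$ and $y\in Y(K)$ such that:

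- $Y$ is defined by polynomials of degree at most $c$ with coefficients in $\Pi(c,d)$;
- the coordinates of $y$ have height at most $cd$ and include homogeneous coordinates for $x$;
- $\dim\mathfrak g_Y(y)\le\alpha d+c\sqrt d$.

For fixed $c$ there are only polynomially many such $Y$. By Corollary 2.4, the $c$-good points of height at most $d$ number $O_{X,c,\varepsilon}(q^{(\alpha+\varepsilon)d})$, for every $\varepsilon>0$.

Suppose Theorem A fails for a sequence $(K_i,X_i)$ with $p_i\to\infty$. Take a nonprincipal ultraproduct. We obtain a field $\mathbb K$ of characteristic zero and a smooth geometrically integral $X\subset\mathbb P^N_{\mathbb K}$.

The divisor $K_X+\alpha H$ is pseudo-effective. Otherwise, by [BDPP], it is negative on a covering family of curves, and that family would exist on almost every $X_i$. Choose a hypersurface section of $X$, defined over $\mathbb K$, containing the set $V$ of Lemma 4.1. Its complement is an ultraproduct of dense open sets $U_i\subset X_i$.

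The bound fails on $U_i$. So $U_i(K_i)$ contains points that are not $i$-good, of arbitrarily large height. Choose one, $x_i$, whose height $d_i$ exceeds $i^2(g_i+1)^2$ and the heights of the coefficients of $X_i$. We will find a fixed $c$ such that $x_i$ is $c$-good for almost all $i$. This contradiction proves the theorem.

*Conventions.* We drop the index $i$. Places, vector bundles on $B$, their sections, degrees and dimensions over $\mathbb F_q$ are taken index by index, and compared using Łoś's theorem. A *standard* number is one independent of $i$. Finite sets have standard cardinality, and constants in $O(\cdot)$ are standard. Thus $\sqrt d/(g+1)$ exceeds every standard number.

Call a closed point *marked* if it is the $j$-th point of its degree $\ell\in(2g,d]$, with $j$ standard. Let $P\subset\mathbb K$ be the field generated by the coefficients of $X$ and the $f_{\mathfrak p}$ for marked $\mathfrak p$. Every element of $P$ lies in $\Pi(c,d)$ for some standard $c$.

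### 5.2. Rigid coordinates

Let $y\subset\mathbb K$ be a finite set of elements of height $O(d)$. Put $h(y)=\sum_{u\in y}h(u)$. Let
$$T(y)\subset\bigoplus_{u\in y}\mathcal O(2(u)_\infty)$$
be the saturated subbundle with generic fibre $\operatorname{Der}_P(P(y),\mathbb K)\subset\mathbb K^y$. A derivation $\partial$ is a section of $T(y)$ at a place $v$ exactly when $\partial u\in\mathcal O_v$ for every $u\in\mathcal O_v$ such that $u$ or $1/u$ lies in $y$. For $y\subset y'$ there is a restriction map $T(y')\to T(y)$.

Put $\mathfrak g(y)=H^0(T(y))$. This equals $\mathfrak g_Y(y)$, where $Y$ is the Zariski closure of the point $y$ over $P$. Let $\mathbf x$ be the set of ratios of the coordinates of $x$. It is enough to find $y\supset\mathbf x$ with
$$\dim\mathfrak g(y)\le\alpha d+O(\sqrt d). \tag{5}$$

Call $y\supset\mathbf x$ *rigid* if $\mathfrak g(y)\to\mathfrak g(\mathbf x)$ is injective. Rigidity is preserved by finite unions, and by adjoining elements of $P(y)$. So the union of all rigid sets is a field $\mathcal F\supset P$, and every finite subset of $\mathcal F$ lies in a rigid set.

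From now on, $y$ and $z$ denote finite subsets of $\mathcal F$, and "large" refers to inclusion. A subspace of $\mathbb K^n$ is *rational* if it is defined over $\mathcal F$. The generic fibre of $T(y)$ is rational.

**Lemma 5.1.** *Let each $A_j$ be a finite sum or difference of polar divisors of elements of $\mathcal F$. Let $\mathcal E\subset\bigoplus\mathcal O(A_j)$ be a subbundle with rational generic fibre. Then every term $S$ of its Harder–Narasimhan filtration has rational generic fibre.*

*Proof.* The map $1\mapsto(1,u)$ embeds $\mathcal O(-(u)_\infty)$ as a subbundle of $\mathcal O^2$. After twisting and taking tensor products of such maps, we may assume that $\mathcal E$ is a subbundle of $\mathcal O^n$. The Plücker point of $S$ has height $-\deg S\le-\deg\mathcal E=O(d)$.

Take a rigid set containing the Plücker ratios of $\mathcal E$, and adjoin those of $S$. Let $\partial$ be a global section of the corresponding tangent bundle that kills $\mathbf x$. As a tangent vector to the Grassmannian, $\partial$ gives a bundle map $S\to\mathcal O^n/S$. It kills the Plücker ratios of $\mathcal E$, so this map lands in $\mathcal E/S$. The map vanishes by comparison of slopes. Hence $\partial=0$, and the enlarged set is rigid. ∎

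### 5.3. Foliations

Fix $z$. Let $\Sigma$ be a finite sum of distinct marked points, possibly zero. For $y\supset z$, let $T_\Sigma(y)\subset T(y)$ be the preimage of $T(z)(-\Sigma)$. We also allow the symbol $\Sigma=\infty$, with $T_\infty(y)=\ker(T(y)\to T(z))$.

Let $S_\Sigma(y)\subset T_\Sigma(y)$ be the part of the Harder–Narasimhan filtration with slopes greater than $2g$. It has the following properties:

- It is globally generated.
- Its sections have codimension $O(g+1)$ in $H^0(T_\Sigma(y))$.
- Its generic fibre is rational, by Lemma 5.1.
- Restriction maps $S_\Sigma(y')$ into $S_\Sigma(y)$ for $y'\supset y$.

Let $\mathfrak f_{z,\Sigma}$ be the $\mathcal F$-space of $P$-derivations $\mathcal F\to\mathcal F$ whose restriction to each $y\supset z$ lies in the generic fibre of $S_\Sigma(y)$. Its *rank at* a finite set $y$ is the dimension of its image in $\mathcal F^y$. A directed inverse limit of finite-dimensional vector spaces surjects onto the stable images. Hence:

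$(\dagger)$ Given $y$, for all large $y'$ the generic image of $S_\Sigma(y')$ in $T(y)$ is the $\mathbb K$-span of the image of $\mathfrak f_{z,\Sigma}$.

**Lemma 5.2.** *For $\Sigma\ne\infty$, the space $\mathfrak f_{z,\Sigma}$ is closed under the Lie bracket.*

*Proof.* Fix $y\supset z$. At a place $v$, choose $u_a\in\{a,1/a\}\cap\mathcal O_v$ for each $a\in y$. Put $\theta_a=f_v\,du_a$ if $a\in z$ and $v\in\Sigma$, and $\theta_a=du_a$ otherwise. These forms identify $T_\Sigma(y)_v$ with a saturated submodule of $\mathcal O_v^y$.

The submodule $S_\Sigma(y)_v$ is also saturated, so it is a graph. That is, for some $I\subset y$ it is cut out by forms
$$\theta'_a=\theta_a-\sum_{b\in I}m_{ab}\theta_b\quad(a\notin I),\qquad m_{ab}\in\mathcal O_v\cap\mathcal F.$$
Only finitely many elements $m_{ab}$ occur as $v$ varies. Let $y'$ contain them and $y$. Since $f_v\in P$ for $v\in\Sigma$, any $\xi,\xi'\in\mathfrak f_{z,\Sigma}$ satisfy
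$$\theta'_a([\xi,\xi'])=\sum_{b\in I}\big(\xi(m_{ab})\theta_b(\xi')-\xi'(m_{ab})\theta_b(\xi)\big).$$

By this formula and $(\dagger)$, for large $y''\supset y'$ the bracket induces an everywhere regular bundle map
$$S_\Sigma(y'')\otimes S_\Sigma(y'')\to T_\Sigma(y)/S_\Sigma(y).$$
Fixing a global section in the first argument gives a map from slopes greater than $2g$ to slopes at most $2g$, which is zero. Since $S_\Sigma(y'')$ is globally generated, the whole map vanishes. ∎

**Lemma 5.3.** *Put $\lambda=h(z)+\sqrt d$. Suppose there is a standard $\delta>0$ such that, for every $y\supset z$, the image of $\mathfrak g(y)\to\mathfrak g(z)$ has dimension at least $\delta\lambda$. Then for some $\Sigma\neq\infty$, the space $\mathfrak f=\mathfrak f_{z,\Sigma}$ has rank $r\ge1$ at $z$, and its field of constants $C\subset\mathcal F$ satisfies $\operatorname{trdeg}_CC(z)\le r$.*

*Proof.* *Choice of $\Sigma$.* Put $s=\#z$ and $\ell=\lfloor\delta'\lambda\rfloor$, where $\delta'>0$ is standard and so small that $s^2\ell\le\delta\lambda/2$ and $\ell\le d$. The ratio $\ell/(g+1)$ exceeds every standard number. By the Weil bound, there are infinitely many marked points of degree $\ell$.

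We choose distinct marked points $\mathfrak p_1,\dots,\mathfrak p_s$ of degree $\ell$ in turn. Put $\Sigma_j=\mathfrak p_1+\dots+\mathfrak p_j$, and let $r_j$ be the rank of $\mathfrak f_{z,\Sigma_j}$ at $z$. For every $y\supset z$, the image of $H^0(S_{\Sigma_j}(y))$ in $\mathfrak g(z)$ has dimension at least $\delta\lambda-s^2\ell-O(g+1)>0$. So $r_j\ge1$.

For large $y$, the image $G_j(y)$ of $S_{\Sigma_j}(y)$ in $T(z)$ has rank $r_j$ and nonnegative degree. Its saturation has degree at most $2h(z)$. Thus it fails to be saturated at no more than $2h(z)/\ell=O(1)$ points of degree $\ell$, with a bound independent of $y$. This set of points increases with $y$. We can therefore choose $\mathfrak p_{j+1}$ outside it for all large $y$.

Since $s\ge r_0\ge\dots\ge r_s\ge1$, there is $j<s$ with $r_j=r_{j+1}$. Put $r=r_j$, $\Sigma=\Sigma_j$, $\mathfrak p=\mathfrak p_{j+1}$ and $G=G_j(y)$. For large $y$, the globally generated sheaf $G_{j+1}(y)$ has rank $r$ and lies in $G\cap T(z)(-\mathfrak p)=G(-\mathfrak p)$. So
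$$G(-\mathfrak p)\text{ is generically generated by global sections.} \tag{6}$$

*Algebraicity.* Fix a standard $e\ge1$. Let $\mathbf z\in\mathcal F^n$ be the vector of all monomials in $z$ of degree at most $e$. Let $O_j$ be the $\mathcal F$-span of the vectors $\xi_1\cdots\xi_i\mathbf z$, for $i\le j$ and $\xi_1,\dots,\xi_i\in\mathfrak f$. Regard the $O_j$ also as subbundles of $\mathcal O^n$. Put $Q_j=O_j/O_{j-1}$, with $O_{-1}=0$, and $R_j=\operatorname{rk}Q_j$.

By Lemma 5.2, the class of $\xi_1\cdots\xi_j\mathbf z$ in $Q_j$ is multilinear and symmetric in the $\xi_i$. It vanishes if $\xi_j$ kills $z$, so it depends only on the restrictions of the $\xi_i$ to $z$. Hence $R_j\le\binom{j+r-1}{r-1}$.

Take $y$ large, and in particular containing the Plücker ratios of all the $O_j$. A local section of $T(y)$ induces a regular map $O_j\to\mathcal O^n/O_j$. By $(\dagger)$ and the previous paragraph, restriction to $S_\Sigma(y)$ gives a regular, generically surjective map $G\otimes Q_j\to Q_{j+1}$.

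By (6), $\mu_{\min}(Q_{j+1})\ge\mu_{\min}(Q_j)+\ell$ whenever $Q_{j+1}\neq0$. Also $\deg Q_0\ge-e\,h(z)$. The last term $O_\infty$ of the filtration is a subbundle of $\mathcal O^n$, so
$$0\ge\deg O_\infty\ge\sum_jR_j\,(j\ell-e\,h(z)).$$
Choose a standard integer $\kappa\ge\max(1,h(z)/\ell)$. At least half of the rank $R=\sum R_j$ comes from indices $j\le2\kappa e$. Therefore $R\le2\binom{2\kappa e+r}{r}$.

The space $O_\infty$ is stable under $\mathfrak f$, so its reduced echelon basis has entries in $C$. It contains $\mathbf z$. Thus the monomials in $z$ of degree at most $e$ span a $C$-space of dimension at most $R=O(e^r)$. Letting $e$ grow gives $\operatorname{trdeg}_CC(z)\le r$. ∎

### 5.4. A maximal algebraic leaf

Call $z$ *admissible* if $\mathbb Q(z)$ is the smallest field of definition of a geometrically integral subvariety $Z\subset X\subset\mathbb P^N$ such that:

- $x$ is a generic point of $Z$ over $P(z)$;
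- $\mathfrak f_{z,\infty}$ has rank $\dim Z$ at $\mathbf x$.

The set $z=\mathbf x$ is admissible, with $Z=\{x\}$. Choose an admissible $z$ for which $r=\dim Z$ is maximal.

**Lemma 5.4.** *For every standard $\delta>0$ and all large $y$, the image of $\mathfrak g(y)\to\mathfrak g(z)$ has dimension less than $\delta(h(z)+\sqrt d)$.*

*Proof.* These images decrease with $y$. If the lemma fails, Lemma 5.3 gives $\mathfrak f=\mathfrak f_{z,\Sigma}$, of rank $r'\ge1$ at $z$, whose constant field $C$ satisfies $\operatorname{trdeg}_CC(z)\le r'$.

Since $\mathfrak f\supset\mathfrak f_{z,\infty}$, the rank of $\mathfrak f$ at $\mathbf x\cup z$ is at least $r+r'$. But $\operatorname{trdeg}_CC(\mathbf x,z)\le r+r'$. So $\mathfrak f$ surjects onto $\operatorname{Der}_C(C(\mathbf x,z),\mathcal F)$, and hence onto $\operatorname{Der}_C(C(\mathbf x),\mathcal F)$.

Let $Z'$ be the Zariski closure of $x$ over $C$. It lies in $X$ because $C\supset P$. It is geometrically integral because $C$ is algebraically closed in $\mathcal F$. Let $z'\subset C$ be a finite set generating its smallest field of definition.

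By $(\dagger)$, for large $y$ the bundle $S_\Sigma(y)$ maps to zero in $T(z')$. Its slopes exceed $2g$, so $\mathfrak f\subset\mathfrak f_{z',\infty}$. Thus $z'$ is admissible.

The constant field of $\mathfrak f_{z,\infty}$ contains $C(z)$. The closure of $x$ over this field has dimension at least $r$ and lies in $Z\cap Z'$. Hence $Z\subset Z'$, and maximality gives $Z=Z'$. Then $z\subset C$, contradicting $r'\ge1$. ∎

**Lemma 5.5.** *There is a standard $\eta>0$ such that, for all large rigid $y$, the kernel $\mathfrak h$ of $\mathfrak g(y)\to\mathfrak g(z)$ satisfies*
$$\dim\mathfrak h\le\alpha d-\eta\,h(z)+r.$$

*Proof.* If $r=0$, then $\mathfrak h=0$ by rigidity. Since $h(z)=O(d)$, any small $\eta$ works.

Let $r\ge1$. Since $x\notin V$, the divisor $K_{\widetilde Z}+\alpha H$ is pseudo-effective. Take a log smooth model $\pi:W\to T$ of $Z$ on which each $u\in z$ is a morphism $T\to\mathbb P^1$. Choose an ample $A$ such that $A-\Delta_T$ and $A-\sum_{u\in z}u^*\mathcal O(1)$ are $\mathbb Q$-effective.

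Spread these data out over $\mathbb Z[1/m]$, with $m$ standard. The inclusion $\mathbb Q(W)=\mathbb Q(z,\mathbf x)\subset\mathbb K$ defines a map $w:B\to W$. Its image lies in no fixed divisor defined over $\mathbb Q$, so $\mathbb Q$-effective divisors have nonnegative degree on $w$. Put $h_A=\deg w^*\pi^*A$. By Lemma 4.2 there is a standard $\eta>0$ with
$$-\deg w^*K^{\log}_{W/T}\le\alpha d-2\eta h_A,\qquad h(z)\le h_A,\qquad\deg w^*\pi^*\Delta_T\le h_A. \tag{7}$$

Fix a standard integer $n\ge r/\eta$. Cover $W$ by finitely many affine open sets on which $\pi^*\Delta_T$ has an equation $\theta\in\mathbb Q(z)$ and each component of $\Delta_W$ has an equation $\varphi$. Let $y$ be a rigid set containing $z$, the ratios of projective coordinates on $W$, and all the functions $\varphi^j/\theta^k$ with $1\le j\le n$ and $0\le k\le n$.

Each $\partial\in\mathfrak h$ defines a regular section of $w^*T_W$ killed by $d\pi$. We bound its logarithmic poles. Let $v$ be a place, and work in a chart containing $w(v)$. Then $0\le v(\varphi)\le v(\theta)$. By Dirichlet's approximation theorem there are $j,k$ in the above ranges with
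$$|j\,v(\varphi)-k\,v(\theta)|\le v(\theta)/n.$$
Choose the sign so that $u=(\varphi^j/\theta^k)^{\pm1}$ lies in $\mathcal O_v$. Then $\partial u\in\mathcal O_v$. Since $\partial\theta=0$, we have $\partial u/u=\pm j\,\partial\varphi/\varphi$. As $j<p$, it follows that $v(\partial\varphi/\varphi)\ge-v(\theta)/n$.

Let $\mathcal T$ be the pullback by $w$ of the relative logarithmic tangent bundle, and put $E=\lfloor\frac1nw^*\pi^*\Delta_T\rfloor$. We have shown that $\mathfrak h$ maps to $H^0(\mathcal T(E))$. The map is injective by rigidity.

The space $\mathfrak h$ contains $H^0(S_\infty(y))$. By admissibility, it therefore generates a subsheaf $G\subset\mathcal T(E)$ of full rank $r$. Such a sheaf contains $\mathcal O^r$ with quotient of length $\deg G$, so $h^0(G)\le\deg G+r$. By (7),
$$\dim\mathfrak h\le\deg\mathcal T+r\deg E+r\le\alpha d-2\eta h_A+\frac rnh_A+r\le\alpha d-\eta\,h(z)+r.\qquad∎$$

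Apply Lemma 5.4 with $\delta=\eta$ and add the two estimates. For large rigid $y$,
$$\dim\mathfrak g(y)\le\alpha d+\eta\sqrt d+r.$$
This is (5), and Theorem A follows. ∎

## References

[ADK] D. Abramovich, J. Denef, K. Karu, *Weak toroidalization over non-closed fields*, Manuscripta Math. 142 (2013).

[AK] D. Abramovich, K. Karu, *Weak semistable reduction in characteristic 0*, Invent. Math. 139 (2000).

[B+] M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman, Y. Zhao, *Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves*, arXiv:1701.02458.

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).

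[BM] V. Batyrev, Yu. Manin, *Sur le nombre des points rationnels de hauteur borné des variétés algébriques*, Math. Ann. 286 (1990).

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[De] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, Pure Appl. Math. Q. 7 (2011).

[ETW] J. Ellenberg, T. Tran, C. Westerland, *Fox–Neuwirth–Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields*, arXiv:1701.04541.

[EV] J. Ellenberg, A. Venkatesh, *Reflection principles and bounds for class group torsion*, Int. Math. Res. Not. (2007).

[Fu] O. Fujino, *Notes on the weak positivity theorems*, Adv. Stud. Pure Math. 74 (2017).

[Gl] J. Glas, *Linear growth and moduli spaces of rational curves*, arXiv:2505.07645.

[HJ] C. Hacon, C. Jiang, *On Fujita invariants of subvarieties of a uniruled variety*, arXiv:1604.01867.

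[HL] M. Hase-Liu, *Birch's theorem over function fields with quadratically many variables*, arXiv:2608.27285.

[Ka] K. Kato, *Logarithmic structures of Fontaine–Illusie*, in Algebraic Analysis, Geometry, and Number Theory (1989); *Toric singularities*, Amer. J. Math. 116 (1994).

[KW] J. Klüners, J. Wang, *$\ell$-torsion bounds for the class group of number fields with an $\ell$-group as Galois group*, arXiv:2003.12161.

[LL] A. Landesman, I. Levy, *Homological stability for Hurwitz spaces and applications*, preprint, 2025.

[LRT] B. Lehmann, E. Riedl, S. Tanimoto, *Non-free sections of Fano fibrations*, arXiv:2301.01695.

[LST] B. Lehmann, A. K. Sengupta, S. Tanimoto, *Geometric consistency of Manin's conjecture*, Compos. Math. 158 (2022).

[Se] A. K. Sengupta, *Manin's conjecture and the Fujita invariant of finite covers*, arXiv preprint, 2017.

[Sh] T. Shioda, *An example of unirational surfaces in characteristic $p$*, Math. Ann. 211 (1974).

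[ST] I. Setayesh, J. Tsimerman, *High $\ell$-torsion rank for class groups over function fields*, arXiv:2006.07987.

[Ta1] S. Tanimoto, *On the linear growth conjecture for del Pezzo fibrations*, arXiv:2612.11080.

[Ta2] S. Tanimoto, *Homological sieve and Manin's conjecture*, arXiv:2605.09896.
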